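\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\0}{{\mathbf 0}}
\newcommand{\pp}{{\mathbf p}}
\newcommand{\qq}{{\mathbf q}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\cc}{{\mathbf c}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\mm}{{\mathbf m}}
\newcommand{\oo}{{\mathbf o}}
\newcommand{\uu}{{\mathbf u}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\yy}{{\mathbf y}}
\newcommand{\zz}{{\mathbf z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dev}{\mathop{\rm dev}\nolimits}
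\newcommand{\sgn}{\mathop{\rm sgn}\nolimits}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Universality in the Hammersley model]{Busemann functions and KPZ universality\\ in the Hammersley model with general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exact formulas show that a few last-passage models have Tracy--Widom fluctuations, and the same behavior is expected whatever the distribution of the weights. We prove this for the Hammersley model. For every distribution of positive i.i.d.\ weights with an exponential moment, the rescaled last-passage times converge to the directed landscape. The main step is a functional central limit theorem for the Busemann function, that is, for the equilibrium measures of the associated fluid system, which are not known explicitly. It follows from a covariance formula that is concentrated at the points where geodesics coalesce.
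\end{abstract}

\maketitle

\section{Introduction}

In the early seventies J.~M.~Hammersley \cite{Ha} turned Ulam's problem on longest increasing subsequences into a problem about random points in the plane. His model has a natural weighted version. Take a Poisson process of intensity one in $\R^2$ and give its points independent positive weights with distribution $F$. For $\pp\le\qq$, the last-passage time $L(\pp,\qq)$ is the largest total weight of an increasing chain of points between $\pp$ and $\qq$. Our only assumption is that
\begin{equation}\label{eq:exp}
\int_0^\infty e^{aw}\,dF(w)<\infty\quad\mbox{for some }a>0 .
\end{equation}
To first order $L(\0,(x,t))$ equals $\gamma\sqrt{xt}$, with $\gamma=\gamma(F)\in(0,\infty)$.

In the classical model all weights equal one. There, Baik, Deift \& Johansson \cite{BDJ} found Tracy--Widom fluctuations of order $n^{1/3}$, and Dauvergne \& Vir\'ag \cite{DV} proved convergence to the directed landscape of \cite{DOV}. Both results rest on exact formulas. For general $F$, Cator \& Pimentel \cite{CPshape,CP} constructed Busemann functions, identified them with the equilibrium measures of an interacting fluid system, and proposed them as a route to cube-root fluctuations. In the classical model the equilibria are Poisson processes, and this gave them the transition from square-root to cube-root scaling of the Busemann function that Howard \& Newman \cite{HN} had conjectured. For other weights they had no description of the equilibria.

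We show that no description is needed. For every $F$ satisfying \eqref{eq:exp}, the equilibrium measure in the diagonal direction rescales to a Brownian motion of some variance $\sigma^2=\sigma^2(F)\in(0,\infty)$ (Theorem \ref{thm:clt}), and the last-passage times rescale to the directed landscape (Theorem \ref{thm:main}). In particular,
\begin{equation}\label{eq:TW}
\frac{L(\0,(n,n))-\gamma n}{(2\sigma^4 n/\gamma)^{1/3}}\ \stackrel{\mathcal D}{\longrightarrow}\ \mbox{the GUE Tracy--Widom law}.
\end{equation}
The transition for the Busemann function also holds for all these weights (Corollary \ref{coro:bus}).

As far as we know, earlier universality results for last-passage times need a degenerate geometry, such as the thin rectangles of Baik \& Suidan \cite{BS} and Bodineau \& Martin \cite{BM}. For exclusion processes, Quastel \& Sarkar \cite{QS} compare with a solvable process having the same equilibria. In rotationally invariant first-passage percolation there is recent progress on fluctuation bounds, by Basu, Sidoravicius \& Sly \cite{BSS} and Armstrong \& Bou-Rabee \cite{AB}. Alevy \& Krishnan \cite{AK} and Bates \& Shen \cite{BaSh} study negative correlation of Busemann increments as a way to reach the exponents. Our argument is not perturbative, and it does not determine the sign of these correlations.

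The starting point is the formula
$${\rm Var}\,B(\0,(x,0))=2\int_0^x\E A(0,y)\,dy$$
for the Busemann function $B$. Here $A(0,y)\ge0$ measures the time during which the rays from $\0$ and $(y,0)$ are close to coalescing. A similar formula holds for the covariance of $B$ with any smooth function of its increments. It comes from exchanging two Poisson points in the same column. It is a Poisson counterpart of the integration by parts with which Gu \& Quastel \cite{GQ} proved, by Stein's method, that Brownian motion is invariant for the KPZ equation.

In our model $A$ is random and depends on $F$. We first show that its mean is bounded, which gives cube-root fluctuations. We then show that $A$ is asymptotically independent of everything macroscopic, which gives the Brownian limit. This loss of memory across scales is in the spirit of Kesten's incipient infinite cluster \cite{Ke}; see also \cite{GPS}. Finally we compare the scaling limit with that of the classical model. Exact solvability is used only in this last step, and only for the classical model.\\

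\paragraph{\bf Overview} Section \ref{sec:shape} collects what we need from \cite{CPshape,CP}. Section \ref{sec:crit} counts the places where two rays can coalesce. Section \ref{sec:cov} proves the covariance formula, and Section \ref{sec:cube} derives tightness on the cube-root scale. Section \ref{sec:coal} studies the environment around a coalescence point. The central limit theorem is proved in Section \ref{sec:clt}, and convergence to the directed landscape in Section \ref{sec:DL}. Three estimates are postponed to the Appendix.

\section{Shape function, rays and regular points}\label{sec:shape}

We write $\eta$ for the weighted Poisson configuration. A point $(x,t)$ has \emph{time} $t$ and \emph{offset} $d=x-t$. A \emph{path} is a polygonal line that is non-decreasing in both coordinates. Its weight is the total weight of the points of $\eta$ on it, without the starting point. Thus $L$ is additive at every point of a geodesic. We set $L(\pp,\qq)=-\infty$ unless $\pp\le\qq$.

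Let $f(x,t)=\gamma\sqrt{xt}$ and $\ell(x,t)=\gamma(x+t)/2$. A bar, or the word \emph{centered}, means that $\ell$ of the displacement has been subtracted. For instance,
\begin{equation}\label{eq:curv}
\bar f(x,t)=-\frac\gamma2\big(\sqrt x-\sqrt t\,\big)^2\asymp-\frac{d^2}{t+|d|}\,.
\end{equation}
The model is invariant in law under translations, the reflection in the diagonal, the half-turn $\pp\mapsto-\pp$ (which reverses paths), and the maps
\begin{equation}\label{eq:sym}
(x,t)\mapsto(e^\theta x,e^{-\theta}t).
\end{equation}
Constants $c,C>0$ may depend on $F$. A bound $O(u^{-\infty})$ means $O(u^{-q})$ for every $q$. We use the Mecke formula and the FKG inequality for Poisson processes \cite{LP}, and the BK inequality \cite{vdB}.

\begin{thm}[{\cite{CPshape}, \cite[Sections 2, 3 and 5]{CP}}]\label{thm:CP}
There are $c_0,\dots,c_4>0$ such that, for $r\ge c_0$ and $c_3\sqrt r\log^2r\le u\le c_4r^{3/2}\log r$,
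$$\P\big(|\bar L(\0,(r,r))|\ge u\big)\le c_1\exp\big(-c_2u/(\sqrt r\log r)\big).$$
For fixed $\alpha\in(\pi,3\pi/2)$, almost surely, every point starts exactly one $\alpha$-ray (a semi-infinite lowest geodesic with direction $\alpha$), any two $\alpha$-rays coalesce, and there is an additive function $B_\alpha$ such that
\begin{equation}\label{eq:bus}
L(\zz_n,\qq)-L(\zz_n,\pp)=B_\alpha(\pp,\qq)\quad\mbox{for all large }n,
\end{equation}
for all $\pp,\qq$ and all sequences $\zz_n$ going to infinity in direction $\alpha$. Moreover $\E B_{5\pi/4}(\0,\pp)=\ell(\pp)$.
\end{thm}

A \emph{ray} has $\alpha=5\pi/4$ unless stated otherwise. We put $B=B_{5\pi/4}$ and $h=B(\0,\cdot)$. The increments of $h(\cdot,0)$ form the equilibrium measure $\nu$ of \cite{CP}. The \emph{loss} of a path from $\pp$ to $\qq$ is $B(\pp,\qq)$ minus its weight. Loss is additive and non-negative, and it vanishes along rays.

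For $S\subset\R^2$ let
$$\dev(S)=\sup\{|L(\pp,\qq)-f(\qq-\pp)|:\ \pp\le\qq\mbox{ in }S\}.$$
Summing over all chains gives
\begin{equation}\label{eq:first}
\E e^{aL(\0,(x,t))}\le\sum_k\frac{(Cxt)^k}{k!^2}\le e^{C'\sqrt{xt}}.
\end{equation}
Theorem \ref{thm:CP}, \eqref{eq:sym}, \eqref{eq:first} and a union bound over a grid of mesh $1/M$ then show that, for large $M$,
\begin{equation}\label{eq:conc}
\E\exp\big(M^{-0.502}\dev([0,M]^2)\big)\le2 .
\end{equation}

For $r\ge1$ let $Q_r=\{-r\le t\le0,\ |d|\le r^{2/3}\}$. Fix $\beta=0.9996$. The letter $\Lambda$ always denotes a large power of two. A point $\zz$ is \emph{$(r,\Lambda)$-regular} if $\dev(\zz+\lambda Q_r)\le\lambda^\beta r^{1/3}$ for all dyadic $\lambda\ge\Lambda$. The next lemma is a form of Newman's straightness argument \cite{Ne}; it is proved in the Appendix.

\begin{lem}\label{lem:reg}
There is $\beta'\in(\beta,1)$ such that the following holds for all $r\ge1$ and $\lambda\ge\Lambda$.
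\begin{enumerate}
\item If $\dev(\zz+2\lambda Q_r)\le(2\lambda)^\beta r^{1/3}$, then geodesics between points of $\zz+\lambda Q_r$ stay in $\zz+2\lambda Q_r$.
\item If $\zz$ is $(r,\Lambda)$-regular, then $|\bar B|\le\lambda^{\beta'}r^{1/3}$ on $\zz+\lambda Q_r$.
\item If $\zz$ is $(r,\Lambda)$-regular, then a path that meets both $\zz+\lambda Q_r$ and a slanted side of $\zz+2\lambda Q_r$ has loss at least $c\lambda r^{1/3}$.
\end{enumerate}
\end{lem}

Given $\lambda$, put $M=\lambda^{0.001}$ and consider the squares $\zz+(iM,jM)-[0,2M]^2$, $(i,j)\in\Z^2$, that lie in $\zz+4\lambda Q_1$. We call $\lambda$ \emph{rough at $\zz$} if the sum of $\dev$ over the squares of some up-right lattice path exceeds $\lambda M^{-0.495}$.

\begin{lem}\label{lem:rough}
A large $\lambda$ is rough at $\zz$ with probability at most $\exp(-\lambda^{0.999})$. Suppose that no dyadic $\lambda\ge\Lambda$ is rough at $\zz$, and put $M=\Lambda^{0.001}$. Then $\zz$ is $(1,\Lambda)$-regular. Moreover the ray from any point of $\zz+Q_1$ has a piece inside $\zz+\frac12\Lambda Q_1$, earlier than $\zz+Q_1$, which spans a rectangle with half-perimeter $M$, aspect ratio in $[1/2,2]$, and $\dev\le M^{0.51}$.
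\end{lem}
\pf There are at most $e^{C\lambda/M}$ lattice paths, and squares three or more steps apart are independent. By H\"older's inequality and \eqref{eq:conc}, the probability is at most $\exp(C\lambda/M-c\lambda M^{-0.997})$.

Suppose $\lambda$ is not rough, and cut a path between two points of $\zz+\lambda Q_1$ into pieces of $\ell^1$-length $M$. Each piece lies in a square. These squares can be chosen on one lattice path, each being used at most three times. So the values of $\dev$ on the rectangles of the pieces add up to at most $3\lambda M^{-0.495}\le\lambda^\beta$. Applying this to a geodesic and to a straight segment bounds $L-f$ from above and below, which proves regularity.

By Lemma \ref{lem:reg}(2) and \eqref{eq:curv}, the ray has offset $o(\Lambda)$ in the box, and the sum of $|\bar f|$ over its pieces is $o(\Lambda)$. There are at least $c\Lambda/M$ pieces. Hence most of them have aspect ratio in $[1/2,2]$, and most have $\dev\le M^{0.51}$.\epf

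In particular, a fixed point $\bb$ is $(1,\Lambda)$-regular for a random $\Lambda$ with all moments. So $B$ has all moments, and
\begin{equation}\label{eq:far}
B(\pp,\bb)-L(\pp,\bb)\ge|\bar f(\bb-\pp)|-C\,(\Lambda+|\bb-\pp|)^{\beta'}\qquad(\pp\le\bb).
\end{equation}

\section{Critical points}\label{sec:crit}

Fix $x_1<x_2$ and put $\bb_i=(x_i,0)$. No constant below depends on $x_1,x_2$. Define
\begin{align*}
Y_i(\pp)&=B(\pp,\bb_i)-L(\pp,\bb_i)\in[0,\infty],\\
\Delta(\pp)&=L(\pp,\bb_2)-L(\pp,\bb_1)=Y_1(\pp)-Y_2(\pp)+B(\bb_1,\bb_2)\qquad(\pp\le\bb_2).
\end{align*}
The function $\Delta$ depends only on the configuration later than $\pp$. By path crossing, it is non-decreasing in $x$ and non-increasing in $t$. It does not increase along geodesics to $\bb_1$, and does not decrease along geodesics to $\bb_2$.

Let $\cC(r,w)$ be the set of points $\zz$ of negative time with the following property. From some $\pp\in\zz+Q_r$ there are paths to $\bb_1$ and $\bb_2$, each of loss at most $w$, which pass through points $\yy_1$ and $\yy_2$ of the horizontal line of $\zz$ with $\Delta(\yy_1)<\Delta(\yy_2)$. We call such $\zz$ \emph{critical}.

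An \emph{$e$-modification below $\zz$} is a change of $\eta$, in a bounded region earlier than $\zz$, that alters no passage time by more than $e$. It alters $B$ by at most $2e$. Therefore
\begin{equation}\label{eq:stable}
\zz\in\cC(r,w)\mbox{ before the modification}\ \Longrightarrow\ \zz\in\cC(r,w+3e)\mbox{ after it.}
\end{equation}
We bound the area $|\cC(r,w)|$ by a modification argument, a method going back to van den Berg \& Kesten \cite{BK}. A heavy geodesic placed below a critical point makes it one of the earliest critical points, and there are few of those.

\subsection{Heavy geodesics}
Let $\vv-\uu=(M,M)$, and let $D$ be a large constant. A path from $\uu$ to $\vv$ is \emph{$(s,K)$-heavy} if it stays in the tube of half-width $D\sqrt{Ms}$ around the segment $\uu\vv$ and, wherever it is cut, both parts have centered weight at least $-Ds$ and a part of duration at least $M/2$ has centered weight at least $Ks$. For other rectangles we transport the definition by \eqref{eq:sym}. Centering then refers to the linear function $\ell'$ tangent to $f$ at $\vv-\uu$.

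\begin{lem}\label{lem:heavy}
Let $M/s$ be large and $T_u=[0,M]^2\cap\{|d|\le u\sqrt{Ms}\}$. Suppose that, with probability at least $3/4$, $\dev(T_u)\le us$ for all $u\ge1$. Let $\cH$ be an increasing event, determined by $\eta\cap T_1\cap\{t\le M/20\}$, on which $\bar L(\0,(m,m))\ge(K+D)s$ for some $m\le M/20$. Then, with probability at least $\P(\cH)^2/2$, all geodesics from $\0$ to $(M,M)$ are $(s,K)$-heavy.
\end{lem}
\pf Condition on the two diagonal translates of $\cH$ that start at times $M/3$ and $3M/5$. They are determined by $U=T_1\cap\{M/3\le t\le2M/3\}$. The lower bounds $L\ge f-us$ on $T_u$ still have probability at least $3/4$, by FKG. So do the upper bounds $L\le f+us$ for the configuration $\eta\setminus U$, by independence. Assume that both hold.

An excursion out of $T_1$ with maximal offset $u\sqrt{Ms}$ has centered weight at most $2us-c\min(u^2s,u\sqrt{Ms})$, while $\bar L\ge-s$ between its endpoints. Hence geodesics stay in $T_{u_0}$ for a constant $u_0$.

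Let $\pp$ lie on a geodesic. If its time is at least $M/3$, the lower bound gives $\bar L(\0,\pp)\ge-Cs$. For earlier $\pp$, write $\bar L(\0,\pp)=\bar L(\0,\pp')-\bar L(\pp,\pp')$, with $\pp'$ on the geodesic at time $M/3$, and use the upper bound. If the time of $\pp$ is at least $M/2$, pass through the first translate of $\cH$ to get $\bar L(\0,\pp)\ge(K+D-C)s$. The part after $\pp$ is treated in the same way.\epf

At this stage we need to know that a gain $s$ costs much less than $e^{-s}$. The proof is in the Appendix.

\begin{lem}\label{lem:cheap}
Fix $K$. For large $M$ and $M^{0.51}\le s\le KM^{0.51}$, with probability at least $\exp(-M^{0.506})$, all geodesics from $\0$ to $(M,M)$ are $(s,K)$-heavy and have weight at most $CM$.
\end{lem}

Let $S$ be a subset of the rectangle $[\uu,\vv]$. Let $\Gamma$ be the heaviest chain of $\eta\cap S$, with ties broken by a fixed ordering, regarded as a path from $\uu$ to $\vv$. Given $\Gamma$, the other points form a Poisson process conditioned on a decreasing event. By FKG they are stochastically dominated by a Poisson process. Hence, for any set $\cS$ of weighted paths, we can couple $\eta$ with a configuration $\tilde\eta$ of law $\P(\,\cdot\mid\Gamma\in\cS)$ so that
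\begin{equation}\label{eq:plant}
\tilde\eta=\eta\mbox{ outside }S\qquad\mbox{and}\qquad\tilde\eta\setminus\Gamma(\tilde\eta)\subset\eta .
\end{equation}
We call this \emph{planting} $\Gamma$. Note that $\P(\tilde\eta\in\cdot)\le\P(\eta\in\cdot)/\P(\Gamma\in\cS)$. Unless stated otherwise, $S$ is the whole rectangle.

A point $\zz\in\cC(r,w)$ is \emph{$\lambda$-leading} if no point of $\cC(r,w)$ is more than $\lambda r$ earlier, and all points of $\cC(r,w)$ on the line of $\zz$ are within $3\lambda r^{2/3}$ of it. The set of $\lambda$-leading points has area at most $6\lambda^2r^{5/3}$.

\begin{lem}\label{lem:neck}
Let $b\ge D$. Let $\zz$ be $(r,\Lambda)$-regular and belong to $\cC(r,bs)$, with paths starting at $\pp$. Let $\uu<\vv\le\pp$, with $\vv$ earlier than $\zz+Q_r$ and with the tube around $\uu\vv$ inside $\zz+\Lambda Q_r$. Suppose that
$$B(\vv,\pp)-L(\vv,\pp)\le bs,\qquad|B(\qq,\qq')-\ell'(\qq'-\qq)|\le bs\ \mbox{ on the tube}.$$
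Plant an $(s,12b)$-heavy geodesic $\Gamma$ from $\uu$ to $\vv$. Then, for $\tilde\eta$, the point $\zz$ is a $\lambda$-leading point of $\cC(r,6bs)$, where $\lambda=\Lambda+Cbs\,r^{-1/3}$.
\end{lem}
\pf Let $E\ge12bs$ be the centered weight of $\Gamma$, and $\mm$ its point at half time. Any path to $\bb_i$ can be extended backwards along a ray of $\tilde\eta$, without changing its new loss, until it starts at a point $\qq$ earlier than $\uu$. Its \emph{gain} is its new weight minus the old value of $B(\qq,\bb_i)$. The Busemann function is unchanged before $\uu$, so the new loss of a path is the maximal gain minus its own gain.

A path that collects no point of $\Gamma$ has gain at most $0$, by \eqref{eq:plant}. Otherwise, its part between the first and the last such point is no heavier than the corresponding part of $\Gamma$, and the rest uses only points of $\eta$. So its gain is at most $E+3bs$, minus the old loss of its part after $\Gamma$. If the first and last points are on the same side of $\mm$, the gain is at most $E-10bs$.

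Follow $\Gamma$, then a geodesic from $\vv$ to $\pp$, then one of the two given paths. The gain is at least $E-3bs$. Hence $\zz\in\cC(r,6bs)$ for $\tilde\eta$, and every path of new loss at most $6bs$ has gain at least $E-9bs$. Such a path meets $\Gamma$ on both sides of $\mm$, and afterwards has old loss at most $12bs$. Lemma \ref{lem:reg}(3) now confines the critical points on the line of $\zz$.

Finally, let $\yy_1,\yy_2$ be earlier than $\uu$, with $Y_i(\yy_i)\le6bs$ for $\tilde\eta$. A geodesic from $\yy_i$ to $\bb_i$ can be rerouted along $\Gamma$ through $\mm$. So $\Delta(\yy_1)\ge\Delta(\mm)\ge\Delta(\yy_2)$ for $\tilde\eta$, and no point earlier than $\uu$ is critical.\epf

\subsection{Counting on the unit scale}
Call a family $\Psi_w(\zz,\eta)\ge0$, non-decreasing in $w$, \emph{stable} if $\Psi_w(\zz,\eta)\le\Psi_{w+3e}(\zz,\tilde\eta)$ for every $e$-modification $\tilde\eta$ below $\zz$.

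\begin{prop}\label{prop:count}
If $\Psi$ is stable and $\E\sup_\zz\Psi_w\le\kappa w^p$ for $w\ge1$, then
$$\E\int_{\cC(1,w)}\Psi_w\,d\zz\le C_p\,\kappa\exp(w^{0.995}).$$
For each $w$, the areas $|\cC(1,w)|$ are uniformly integrable over $x_1<x_2$.
\end{prop}
\pf Let $n(w)$ be the left side, with $\zz$ restricted to a bounded set. Take $w$ large, and let $\Lambda$ be the least power of two for which $M=\Lambda^{0.001}$ and $s=M^{0.51}$ satisfy $s\ge w$.

Suppose that $\lambda\ge\Lambda$ is the largest dyadic rough scale at $\zz$. Resample $\eta$ in $\zz+4\lambda Q_1$. Chains in this box weigh at most $C\lambda$ before resampling, by regularity, and also afterwards with probability at least $1/2$. In that case we have a $C\lambda$-modification. The resampled configuration is independent of the roughness of $\lambda$. By \eqref{eq:stable}, these points contribute at most
\begin{equation}\label{eq:roughpart}
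2\sum_{\lambda\ge\Lambda}\exp(-\lambda^{0.999})\,n(C\lambda).
\end{equation}

If there is no such scale, Lemma \ref{lem:rough} gives a piece $[\uu_0,\vv_0]$ of the ray from $\pp$. Let $\uu,\vv\in\zz+\Z^2$ be closest to the points that trisect the segment $\uu_0\vv_0$. For $\qq\in[\uu_0,\vv_0]$,
$$L(\uu_0,\qq)\le B(\uu_0,\qq)\le L(\uu_0,\vv_0)-L(\qq,\vv_0).$$
Since $\dev\le s$ on this rectangle, the hypotheses of Lemma \ref{lem:neck} hold with a constant $b$. There are $O(\Lambda^4)$ choices of $(\uu,\vv)$. For each of them, plant a geodesic as in Lemma \ref{lem:cheap}. This is a $C\Lambda$-modification that makes $\zz$ a $2\Lambda$-leading point. So these points contribute at most $C\Lambda^4e^{M^{0.506}}\Lambda^2\kappa(C\Lambda)^p\le\kappa\exp(w^{0.995})$.

The number $n^*=\sup_{w\ge w_0}\exp(-w^{0.995})\,n(w)$ is finite, and we have shown that $n^*\le\kappa+n^*/2$ if $w_0$ is large. Letting the bounded set grow proves the first claim.

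For the second, take $\Psi_w=\log(2+|\cC(1,w)\cap\{\mbox{later than }\zz\}|)$. It is stable by \eqref{eq:stable}. By the first claim with $\Psi=1$ and Jensen's inequality, $\E\sup\Psi_w\le Cw$. Its integral over $\cC(1,w)$ is $\int_0^{|\cC(1,w)|}\log(2+u)\,du$, which therefore has bounded mean.\epf

\section{A covariance formula for the Busemann function}\label{sec:cov}

Consider finitely many points $\bb_i=(x_i,0)$, and move $\pp$ to the right along a horizontal line of negative time. The vector $Y=(Y_i(\pp))_i$ is piecewise constant. It jumps only on the columns of Poisson points and of the $\bb_i$, and at each jump all coordinates move in the same direction. If $Y^-\le Y^+$ are the two values at a jump, we fill it in by the curve
\begin{equation}\label{eq:fill}
s\mapsto\min(Y^-+s,\,Y^+),\qquad s\ge0,
\end{equation}
run in the appropriate direction. For $x_1<x_2$, the difference $Y_1-Y_2$ is non-decreasing along the resulting continuous curve. Define
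$$A_w(x_1,x_2)=A_w(x_2,x_1)=\int_{-\infty}^0dt\int(w-Y_1\vee Y_2)_+\,d(Y_1-Y_2),\qquad A=\int A_w\,dF(w).$$
The inner integral is at most $w^2$, because $Y_1\vee Y_2\ge|Y_1-Y_2|$. It vanishes unless $\Delta$ jumps at a point with $Y_1<w$ on its left and $Y_2<w$ on its right. There $h$ does not jump, so the nearby points of the line are critical. Thus
\begin{equation}\label{eq:AC}
A_w\le w^2\,|\cC(1,w)| .
\end{equation}
By Proposition \ref{prop:count} and \eqref{eq:exp}, $\E A(x_1,x_2)$ is bounded.

\begin{prop}\label{prop:cov}
Let $H=(h(x_i,0))_{i\le k}$. Let $\phi$ be smooth and bounded, with bounded gradient, and unchanged when a constant is added to all coordinates. For every bounded interval $I$,
$${\rm Cov}\big(\phi(H),\nu(I)\big)=\sum_i\int_I\sgn(x_i-y)\int\E\big[A_w(x_i,y)\,\langle\partial_i\phi\rangle\big]\,dF(w)\,dy,$$
where $\langle\partial_i\phi\rangle$ is a random average of values of $\partial_i\phi$ on $H+[0,w]^k$.
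\end{prop}
\pf Treat $(y,0)$ as one more endpoint. A new point of weight $w$ at $\pp=(x,t)$ increases $H_i$ by $G_i=(w-Y_i(\pp))_+$, up to a common constant. Put
$$\Theta=\int_0^{G_y}\phi\big(H+(G-s)_+\big)\,ds,\qquad c_i=\int_0^{G_i\wedge G_y}\partial_i\phi\big(H+(G-s)_+\big)\,ds .$$
The substitution $s\mapsto G_y-s$ shows that $d\Theta=\phi(H+G)\,dG_y-\sum_ic_i\,d(Y_i-Y_y)$ along the curve. Multiply by $a_T(x)=(1+x/T)_+$ and integrate. As $\Theta=0$ for $x>y$,
\begin{equation}\label{eq:ibp}
-\int a_T\,\phi(H+G)\,dG_y=\frac1T\int_{-T}^\infty\Theta\,dx-\sum_i\int a_T\,c_i\,d(Y_i-Y_y).
\end{equation}
We apply $\E\int_Idy\int dt\int dF(w)$ and let $T\to\infty$. The last term gives the right side of the proposition, by dominated convergence.

\emph{The left side of \eqref{eq:ibp}.} It is absolutely integrable. Indeed, the variation of $G_y$ on $\{x\ge-T\}$ is at most $2w+2B((-T,t),(y,t))$, and by \eqref{eq:far} it vanishes unless $|t|\le C(T+w+\Lambda)$.

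By the Mecke formula, the jumps on columns of Poisson points give an integral over two added points in the same column, one of which moves past the other. Let $v^+\ge v^-$ be the vectors of values of $h$ at the endpoints when the two points are, respectively, comparable and incomparable. By \eqref{eq:fill}, the jump contributes the integral of $\phi(v)\,dv_y$ along the curve $\max(v^+-s,v^-)$. This curve is run from $v^+$ to $v^-$ when the lower point moves, and from $v^-$ to $v^+$ when the upper point moves. Exchanging the two points changes the sign, so these jumps cancel.

Only the jump at $x=y$ remains, where $G_y$ drops to zero. Its size is the atom that the added point creates in $\nu$. By the Mecke formula again, the left side gives $\E[\phi(H)\int_Ia_T\,d\nu]$, which tends to $\E[\phi(H)\nu(I)]$.

\emph{The middle term.} Let $m_y(\qq)$ be the amount by which deleting $\qq\in\eta$ lowers $L(\zz_n,(y,0))$ for large $n$. By the Mecke formula the term is
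$$\int_I\E\Big[\frac1T\sum_{\qq\in\eta\cap\{x>-T\}}m_y(\qq)\,\phi_\qq\Big]dy .$$
Here $\phi_\qq$ is bounded, and equals $\phi(H)$ if $m_{x_i}(\qq)$ does not depend on $i$.

Now $m_y(\qq)$ is at most the weight of $\qq$, hence at most $|\qq|^{1/2}$ for distant $\qq$, and it vanishes off the ray from $(y,0)$. It depends on $y$ only through $Y_y\wedge|\qq|^{1/2}$ on the line of $\qq$. By \eqref{eq:far} and \eqref{eq:bus}, this function is the same for any two endpoints once $\qq$ is distant enough. So, for finitely many endpoints, the values $m(\qq)$ agree for all but finitely many $\qq$.

The sums $S_T(y)=T^{-1}\sum m_y(\qq)$ are bounded in $L^2$, by regularity. Along a subsequence they converge weakly to a limit that does not depend on $y$. Changing $T$ by a constant changes $S_T$ by $o(1)$, again by regularity. So the limit is invariant under horizontal translations, and is therefore constant. The middle term tends to a constant multiple of $\E\phi(H)$, and the case $\phi=1$ shows that the constant is $\E\nu(I)$.\epf

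\begin{thm}\label{thm:diff}
We have $\|\bar h(x,0)\|_p\le C_p\sqrt x$ for all $p$ and $x\ge1$. Moreover
$${\rm Var}\,h(x,0)=2\int_0^x\E A(0,y)\,dy\qquad\mbox{and}\qquad\liminf_{y\to\infty}\E A(0,y)>0 .$$
\end{thm}
\pf Let $Z=\bar h(x,0)$. The family $\Psi_w=(|Z|+w)^{2p-2}$ is stable. By \eqref{eq:AC} and Proposition \ref{prop:count}, we may take $\phi=Z^{2p-1}$ and $I=(0,x]$ in Proposition \ref{prop:cov}, after a truncation. We obtain $\E Z^{2p}\le C_p\,x\,\E(|Z|+1)^{2p-2}$. Induction gives the moment bound, and $p=1$ gives the variance formula.

For the lower bound, fix $w>0$ with $F(w)<1$. Since $A\ge cA_w$, it suffices to bound $A_w$ from below in probability. Let $\psi(u)=\int_0^u(w-s)_+ds$. Along the ray that ends at $\bb_2$, the function $Y_1$ increases from $0$ to $\infty$. Inside the rectangle spanned by a step $\qq\to\qq'$ of this ray we have $Y_2=0$. By the monotonicity of $\Delta$, on each line of the rectangle $Y_1$ runs from at most $Y_1(\qq)$ to at least $Y_1(\qq')$. Hence
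$$A_w\ge\sum_{\rm steps}(\mbox{duration of the step})\cdot\big(\psi(Y_1(\qq'))-\psi(Y_1(\qq))\big).$$
If $A_w<\eps w^2/2$, some step of duration less than $\eps$ has $Y_1(\qq)<w\wedge Y_1(\qq')$. When $x_2-x_1$ is large, $\qq$ has time below $-1$ with high probability, by \eqref{eq:far}. All $\zz$ later than $\qq'$ with $\qq\in\zz+Q_1$ then belong to $\cC(1,w)$, and they form a set of area at least one.

By \eqref{eq:roughpart}, the expected area of critical points with a rough scale $\lambda\ge\Lambda$ is small for large $\Lambda$. For the other $\zz$ above, Lemma \ref{lem:reg}(3) shows that $\zz+2\Lambda Q_1$ contains two Poisson points whose times differ by less than $\eps$. Resampling this box, as for \eqref{eq:roughpart}, bounds their expected area by $C(\Lambda)\eps$. So $\P(A_w<\eps w^2/2)\le1/2$ for small $\eps$ and large $x_2-x_1$.\epf

\section{Cube-root fluctuations}\label{sec:cube}

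For $r\ge1$ write $[y,s]=(sr+yr^{2/3},sr)$, and set
$$L_r(y,s;y',s')=r^{-1/3}\bar L([y,s],[y',s']),\qquad h_r(y,s)=r^{-1/3}\bar h([y,s]).$$
We say that a quantity is \emph{rescaled} if it is written in these coordinates and weights are divided by $r^{1/3}$. Diffusive equilibria lead to cube-root fluctuations, as in Cator \& Groeneboom \cite{CG2}. We give the argument, which uses no independence of increments, in the Appendix.

\begin{prop}\label{prop:tight}
For all $p$ and all $r,\lambda\ge1$,
$$\|L_r(0,0;0,1)\|_p+\|h_r(0,1)\|_p\le C_p,\qquad\|\dev(\lambda Q_r)\|_p\le C_p\,\lambda^{0.4}r^{1/3}.$$
On bounded sets, $h_r$ and the rescaled $L-f$ are asymptotically equicontinuous in probability. The latter is uniformly small on pairs whose times are close.
\end{prop}

Thus a given point is $(r,\Lambda)$-regular with probability $1-O(\Lambda^{-\infty})$, uniformly in $r$. The pair $(L_r,h_r)$ has continuous subsequential limits $(\cL,\mathfrak h)$. In any such limit $\cL$ has independent increments in time, and
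\begin{equation}\label{eq:shear}
\cL(y,s;y',s')+\frac\gamma8\,\frac{(y'-y)^2}{s'-s}
\end{equation}
is invariant in law under translations, the half-turn and the shears $(y,s)\mapsto(y+\theta s,s)$. The shears are the limits of \eqref{eq:sym}. By Lemma \ref{lem:reg} maximizers are tight. Hence $\cL$ satisfies the composition law at intermediate times, and $\mathfrak h(y',s')=\max_y\{\mathfrak h(y,s)+\cL(y,s;y',s')\}$.

\begin{lem}\label{lem:signs}
There is $\kappa>0$ such that, for large $r$, each of the events $\{L_r(0,0;0,1)>\kappa\}$ and $\{L_r(0,0;0,1)<-\kappa\}$ has probability at least $\kappa$.
\end{lem}
\pf It suffices to show that $\cL(0,0;0,1)$ takes both signs in every limit. Its mean is at most zero. If it is never negative, it vanishes, and so does \eqref{eq:shear} for $s=0$, $s'=1$. Then $\mathfrak h(\cdot,1)$ is semiconvex, hence locally Lipschitz. But by Theorem \ref{thm:diff} its increments over length $y$ have second moment at least $cy$ and fourth moment at most $Cy^2$. This is a contradiction as $y\to0$.

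Suppose it is never positive. Then $\cL(y,k;y',k+1)\le-\gamma(y'-y)^2/8$ for all $y,y'$. Let $I_j=[j\eps,(j+1)\eps]$. For small $\eps$, the event that $\cL(y,0;y,1)=0$ for some $y\in I_0$ has probability $p<1$. Choose $k$ with $3p^k<1$, and let $M_j$ be the maximum of $\cL(\cdot,0;\cdot,k)$ over $I_0\times I_j$. Then $M_j=0$ is possible only for $|j|\le1$, and has probability at most $p^k$. So $\sum_j\E e^{\lambda M_j}<1$ for large $\lambda$. By the composition law, $\E e^{\lambda\cL(0,0;0,km)}$ decays exponentially in $m$. This contradicts Jensen's inequality and $\E\cL(0,0;0,t)\ge-Ct^{1/3}$.\epf

\begin{coro}\label{coro:heavy}
There is $s_0$ such that, for every $K$ and large $r$, with probability at least $c(K)>0$ all geodesics from $\0$ to $(r,r)$ are $(s_0r^{1/3},K)$-heavy.
\end{coro}
\pf For large $s_0$, Proposition \ref{prop:tight} gives the hypothesis of Lemma \ref{lem:heavy}. Let $\cH$ be the event that each of $m$ consecutive diagonal squares of side $\rho=r/(20m)$ has a corner-to-corner path in $T_1$ of centered weight at least $\kappa\rho^{1/3}$. For large $m$, the geodesic of each square stays in $T_1$ with high probability, so $\P(\cH)\ge(\kappa/2)^m$. The total centered weight is of order $m^{2/3}r^{1/3}$.\epf

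The last result of this section uses the counting argument of Basu, Hoffman \& Sly \cite{BHS}. We call the rays with direction $-(e^{-\theta},e^\theta)$ \emph{$\theta$-rays}, and write $h^\theta$ for their Busemann function. Suppose that the $\theta$-ray and the $(-\theta)$-ray from $\vv$ pass on opposite sides of $\uu$, and that $\vv'$ is not earlier than $\vv$. A geodesic from $\uu$ to $\vv'$ must meet one of the two rays. Therefore
\begin{equation}\label{eq:cross}
L(\uu,\vv')-L(\uu,\vv)\le\max_\pm\big(h^{\pm\theta}(\vv')-h^{\pm\theta}(\vv)\big).
\end{equation}

\begin{lem}\label{lem:coal}
Let $\cK\subset\{s<0\}$ be compact. With probability tending to one as $r\to\infty$ and then $\eps\to0$, for all $|y|\le\eps$ the difference $L_r(\pp;y,0)-L_r(\pp;0,0)$ does not depend on $\pp\in\cK$.
\end{lem}
\pf Fix $R$. Consider paths that cross a unit time interval inside $\{|y|\le R\}$, with rescaled centered weight at least $-R$. We claim that the largest number of such paths without common Poisson points is tight.

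Cut the time interval into $m$ strips, and their boundary lines into intervals of length $c\,m^{-2/3}$. Take a strip and an interval on each of its boundaries. By Lemma \ref{lem:signs}, equicontinuity and \eqref{eq:shear}, they are joined by a path of centered weight above $-\kappa m^{-1/3}/2$ with probability at most $1-\kappa/2$. By BK, the number of disjoint such paths is tight. So all but a tight number of our paths have centered weight at most $-\kappa m^{2/3}/2$. This is below $-R$ for large $m$, which proves the claim.

Take $\theta=ur^{-1/3}$, with $u$ so large that the $(\pm\theta)$-rays from $\0$ are likely to pass on opposite sides of $\cK$. Put $\rho=(2n\theta)^{-3}$, and consider the $2k\theta$-rays from $\0$ for $0\le k\le n$. They are ordered. By the claim on scale $\rho$, applied between times $-2\rho$ and $-\rho$, only a tight number of neighboring pairs share no Poisson point before time $-\rho$. By \eqref{eq:sym}, if $n$ is large, the $(\pm\theta)$-rays from $\0$ are likely to share a point $\mm$ before time $-\rho/2$.

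In the same way, the claim and translation invariance show that, for small $\eps$, the $(\pm\theta)$-rays from $[\pm\eps,0]$ are likely to join those from $\0$ after time $-\rho/2$. Then the $(\pm\theta)$-rays from all $[y,0]$ with $|y|\le\eps$ pass through $\mm$. Using \eqref{eq:cross} in both directions gives $L(\pp,\vv')-L(\pp,\vv)=L(\mm,\vv')-L(\mm,\vv)$ for any two such points $\vv,\vv'$ and $\pp\in\cK$.\epf

\section{The environment around a coalescence point}\label{sec:coal}

\subsection{Counting on larger scales}
Write $\cC_r=\cC(r,r^{1/3})$. Fix $\zz$, $r$ and $\Lambda$. Put $Q^\lambda=\zz+\lambda Q_r$, and let $S\subset Q^\Lambda$. Let $\eta^S$ and $\eta^\lambda$ be obtained from $\eta$ by resampling $S$ and $Q^\lambda$, all resamplings being independent. For dyadic $\lambda\ge\Lambda$, let $E_\lambda$ be the event that $\dev(Q^\lambda)>\lambda^\beta r^{1/3}$ for at least one of $\eta$, $\eta^S$ and $\eta^\mu$, where $\mu$ is dyadic and $\Lambda\le\mu\le\lambda$. Put $E=\bigcup E_\lambda$. Outside $E$, the point $\zz$ is $(r,\Lambda)$-regular for both $\eta$ and $\eta^S$. If also $\zz\in\cC_r$, then $\zz\in\cC_{\Lambda^3r}$ for $\eta^S$, by \eqref{eq:stable}.

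\begin{lem}\label{lem:resample}
For every $q$, $\ \P(\zz\in\cC_r,\ E)\le C_q\sum_{\lambda\ge\Lambda}\lambda^{-q}\,\P(\zz\in\cC_{\lambda^3r})$.
\end{lem}
\pf We have $\P(E_\lambda)=O(\lambda^{-\infty})$. So $E$ is covered, up to a null set, by the events $E_\lambda\setminus E_{2\lambda}$. Define $E'_\lambda$ like $E_\lambda$, but using only the points in $Q^{2\lambda}$. By Lemma \ref{lem:reg}(1), $E'_\lambda$ and $E_\lambda$ agree outside $E_{2\lambda}$. Hence $\P(E'_\lambda)=O(\lambda^{-\infty})$. Moreover $E'_\lambda$ is independent of $\eta^{2\lambda}$.

Outside $E_{2\lambda}$, the passage times of $\eta$ and $\eta^{2\lambda}$ differ by at most $2(2\lambda)^\beta r^{1/3}$. To see this, replace the part of a geodesic between its first and last points in $Q^{2\lambda}$. By \eqref{eq:stable}, $\zz\in\cC_r$ then implies that $\zz\in\cC_{\lambda^3r}$ for $\eta^{2\lambda}$. Summing over $\lambda$ proves the lemma.\epf

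\begin{prop}\label{prop:transfer}
For large $r$ we have $\E|\cC_r|\le Cr^{5/3}$, and consequently
\begin{equation}\label{eq:E}
\int\P(\zz\in\cC_r,\ E)\,d\zz\le O(\Lambda^{-\infty})\,r^{5/3}.
\end{equation}
Fix $R$. For each $\zz$ let $\Sigma$ be a horizontal strip, possibly the whole plane. Let $\cE$ be an event determined by $\eta\setminus\Sigma$ and by the passage times between points of $Q^R\cap\Sigma$. If $\P(\cE\mid\eta\setminus\Sigma)\le\eps$, then
\begin{equation}\label{eq:transfer}
\int\P(\zz\in\cC_r,\ \cE)\,d\zz\le C_R\sqrt\eps\,r^{5/3}.
\end{equation}
\end{prop}
\pf Restrict $\zz$ to a bounded set, and let $n^*<\infty$ be the supremum of $r^{-5/3}\E|\cC_r|$ over $r\ge r_0$. By Lemma \ref{lem:resample}, for a large fixed $\Lambda$ the points that are not $(r,\Lambda)$-regular contribute at most $n^*/2$. At a regular critical point, Lemma \ref{lem:neck} applies with $\uu=\zz-(3r,3r)$, $\vv=\zz-(2r,2r)$, $s=s_0r^{1/3}$ and $b=b(\Lambda)$. By Corollary \ref{coro:heavy}, these points contribute at most a constant. So $n^*\le C$.

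For \eqref{eq:transfer}, take $\Lambda\ge2R$ and $S=Q^\Lambda\cap\Sigma$. Define $\cE'$ like $\cE$, with passage times computed from $\eta\cap S$. By Lemma \ref{lem:reg}(1), $\cE'$ agrees with $\cE$ outside $E$. The event that the two sets of passage times differ depends only on $\eta\cap\Sigma$, so $\P(\cE'\mid\eta\setminus S)\le\eps+O(\Lambda^{-\infty})$. Given $\eta\setminus S$, the event $\cE'$ is independent of $\eta^S$. Hence the integral is at most
$$O(\Lambda^{-\infty})\,r^{5/3}+\big(\eps+O(\Lambda^{-\infty})\big)\,\E|\cC_{\Lambda^3r}| .$$
Choose $\Lambda$ of order $\eps^{-1/10}$.\epf

\subsection{The cell of the coalescence point}
Choose, measurably, a point $\cc$ with $Y_1(\cc)=Y_2(\cc)=0$ such that no point with this property is more than one unit of time later. Let $\pi_i$ be the ray to $\cc$, followed by a geodesic from $\cc$ to $\bb_i$. These paths have zero loss. At times more than one unit after $\cc$ they satisfy $\Delta(\pi_1)<B(\bb_1,\bb_2)<\Delta(\pi_2)$.

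Tile the plane by translates of $\{[y,s]:|y|\le W+1,\ 0\le s\le1\}$, where $W\ge1$, with an independent uniform shift. Let $\sQ$ be the cell that contains $\cc$, and let $\eta'$ be $\eta$ resampled in $\sQ$. In the rest of this section, weights are centered and rescaled, and coordinates are taken relative to $\sQ$. We write $g_i=L(\cdot,\bb_i)$. Probabilities are estimated for large $r$, and for $x_2-x_1$ large depending on $r$.

\begin{lem}\label{lem:cell}
\begin{enumerate}
\item Consider an event determined by the passage times in a fixed bounded region. If it is sufficiently unlikely for a Poisson configuration, then it is unlikely for $\eta$ and $\eta'$, seen from $\sQ$.
\item For $\eta$ and $\eta'$, the functions $L-f$, $B$, $Y_1$, $Y_2$ on $\sQ$ are tight and asymptotically equicontinuous in probability.
\item If $W$ is large and then $\kappa$ is small, with high probability $\Delta([W,1])-\Delta([-W,1])\ge\kappa$.
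\end{enumerate}
\end{lem}
\pf By \eqref{eq:far}, the point $\zz=[0,2]$ lies below the axis with high probability. It then belongs to $\cC_{r'}$, with $r'=(2W+2)^{3/2}r$. Given $\eta$, it is uniform on a set of area at least $r^{5/3}$. So \eqref{eq:E} and \eqref{eq:transfer} bound probabilities at this random point. Take $S=\sQ$. For large $\Lambda$, with high probability $\zz$ is regular for $\eta$ and $\eta'$, and belongs to $\cC_{\Lambda^3r'}$ for $\eta'$. Now \eqref{eq:transfer} gives (1).

By criticality and Lemma \ref{lem:reg}(3), $Y_i$ is bounded at some point of the line $s=2$ at bounded distance. Hence $Y_i$ is bounded on $\sQ$. By Lemma \ref{lem:reg}(3) again, geodesics from $\sQ$ to $\bb_i$ cross $s=2$ at bounded distance, and rays from $\sQ$ cross $s=-1$ at bounded distance. So $g_i$ and $h$ inherit the modulus of continuity of $L$, which is controlled by (1). This proves (2).

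Let $y_i$ be the position of $\pi_i$ at time $1$. The argument above, for cells of a fixed width, shows that the displacement of $\pi_i$ in the unit of time after $\cc$ is tight. So $|y_1|,|y_2|<W$ with high probability if $W$ is large.

Next, $y_1$ and $y_2$ are unlikely to be close. Fix a small $\iota$, and let $\pp$ be the point of $\pi_1$ at time $1-\iota$. If $y_2-y_1$ is small enough, then by (2) there is a path from $\pp$ through $[y_2,1]$ to $\bb_2$ with loss at most $\iota^{1/3}$. The line $s=1$ then meets $\cC_{\iota r}$ in a segment of unscaled length $2(\iota r)^{2/3}$. The unscaled time of this line is uniform on an interval of length $r$. By Proposition \ref{prop:transfer}, this has probability at most $C\iota$. So $y_2-y_1\ge\eps$ with high probability, for small $\eps$.

Suppose that the inequality in (3) fails. Then $Y_1([y_2,1])\le\kappa$. Consider
$$J(u,v,y)=h([u,-1])+L_r(u,-1;v,0)+L_r(v,0;y,1)+g_1([y,1])$$
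on a large bounded set. The positions of $\pi_1$ and $\pi_2$ give two triples within $\kappa$ of the maximum. They agree in $u$ and $v$, and differ by at least $\eps$ in $y$. By \eqref{eq:transfer}, with $\Sigma=\{|s|\le1\}$, it suffices to show that this is unlikely for deterministic $h$ and $g_1$, uniformly in these functions.

We may replace $L_r$ by a limit $\cL$ and let $v$ range over $\R$; the errors do not depend on $h$ and $g_1$. Put $c=\gamma/8$ and $J^*(k)=\max\{J+2ck(u-2v+y)\}$. Shift $v$ by $k$, and use the invariance of \eqref{eq:shear} in the two independent strips. This shows that $J^*(k)$ has the law of $J^*(0)+2ck^2$. So the non-negative variable $J^*(k)+J^*(-k)-2J^*(0)$ has mean $4ck^2$. On our event it is at least $2ck\eps-2\kappa$. With $k=2\kappa/(c\eps)$, the probability is at most $8\kappa/(c\eps^2)$.\epf

\subsection{Prescribing the coalescence}
We first imitate a single point of macroscopic weight.

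\begin{lem}\label{lem:string}
Fix $k^*$ and $e,\eps,\rho>0$. For large $r$ and every $k\in[1,k^*]$, one can plant a path, called a string, with the following properties. The planting conditions on an event of probability at least $c(k^*,e,\eps,\rho)>0$, determined by the region $\{|y|\le1/4,\ 0\le s\le\rho\}$. The string stays in $\{|y|\le\rho\}$, begins and ends on $\{y=0\}$, and has weight at least $k-e$. Outside an exceptional event for the original configuration, every path between two of its points has weight at most $k+e$. The exceptional event has probability at most $\eps$, does not depend on $k$, and is determined by passage times in a bounded region.
\end{lem}
\pf Take $K$ large and then $\iota$ small. By Corollary \ref{coro:heavy} and tightness, there is a bounded $K'=K'(r)\ge K$ such that a geodesic of duration $\iota$ is heavy, with weight in $[K',K'+1]\iota^{1/3}$, with probability bounded below. Plant $m=\lfloor k/(K'\iota^{1/3})\rfloor$ consecutive geodesics of this kind, each with $S$ equal to its rectangle intersected with $\{|y|\le1/4\}$. Their total duration is less than $\rho$, and their total weight is at least $k-e$.

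An excursion from one of them to $|y|=1/4$ and back uses only original points. With high probability it has weight below $-c/\iota$. So the planted paths are geodesics of the new configuration.

Split a path between two points of the string at its first and last visits to each planted geodesic. A part within one geodesic weighs at most $(K'+C)\iota^{1/3}$. A link from the $i$th to the $j$th geodesic uses only original points. By Proposition \ref{prop:tight} it weighs at most
$$X_i\sqrt{j-i}\;\iota^{1/3}\le(X_i^2+j-i)\,\iota^{1/3},$$
with $\E X_i^2\le C$. The total is at most $k+\iota^{1/3}(Cm+\sum_{i\le m}X_i^2)$. The last term is largest for $k=k^*$, where its mean is at most $Ck^*/K$.\epf

The next proposition is the heart of the paper. With probability bounded below, the inside of the cell produces a value of $A_w$ whose law does not depend on the outside. In its statement $w$ and $A_w$ are not rescaled.

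\begin{prop}\label{prop:forget}
Fix $w$ and $\eps>0$. There are $W$, $c>0$, a strip $\Sigma=\{s_-\le s\le s_+\}$ with $0<s_-<s_+<1$, and for each large $r$ a function $A^*$ of $\eta\cap\sQ\cap\Sigma$, not depending on $x_1,x_2$, with the following property. Call a cell $\sQ$ with a configuration outside it \emph{good} if, for a fresh Poisson configuration in $\sQ$, there is an event $\cP$ such that
\begin{itemize}
\item $\cP$ is determined by the points in $\sQ\setminus\Sigma$ and has probability at least $c$;
\item given $\cP$, with probability at least $1-\eps$ we have $A_w=A^*$, and $\cc$ lies in $\sQ$ with time in $[s_-+c,s_+-c]$.
\end{itemize}
Then the cell of $\cc$, with the configuration outside it, is good with probability at least $1-\eps$.
\end{prop}
\pf We shall ask for finitely many properties of $\eta'$. By Lemma \ref{lem:cell}, the parameters can be chosen so that they all hold with probability at least $1-\eps^2$. By Markov's inequality, with probability at least $1-\eps$ their conditional probability given $(\sQ,\eta\setminus\sQ)$ is at least $1-\eps$. We show that such a pair is good.

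\emph{Step 1: parameters.} Take $W$ and $\kappa\le1$ from Lemma \ref{lem:cell}(3), and put $e=\kappa/100$. We ask that $L-f$, $B$, $Y_1$, $Y_2$ be bounded on $\sQ$ by a constant $K$. Choose $\delta$ so small that, on $\sQ$, $|L-f|\le e$ for times at most $2\delta$ apart, and $h,g_1,g_2$ vary by at most $e$ over distances up to $2\delta$. For small $\delta$, a path of duration at most $2\delta$, with endpoints in $\{|y|\le W+\frac12\}$ and weight within $e$ of optimal, then stays within $1/4$ of the straight segment.

Write $g_i^\pm$ and $\Delta^\pm$ for the values at $[\pm W,1]$. They depend only on the outside of $\sQ$. Let $k$ be large in terms of $W,K,\delta$, and put
$$k_-=k,\qquad k_+=k+g_1^--g_2^++\tfrac12(\Delta^-+\Delta^+).$$
Then $|k_+-k|\le CK$, and by Lemma \ref{lem:cell}(3),
\begin{equation}\label{eq:tune}
k_-+g_1^-\ge k_++g_1^++\kappa/2,\qquad k_++g_2^+\ge k_-+g_2^-+\kappa/2 .
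\end{equation}
Now choose $\eps_1,\delta',\eps_2,\rho$ in this order, each sufficiently small. Put
$$s_-=1-\delta,\quad s_+=1-2\rho,\quad\oo=[0,s_-],\quad\ee_1=[-W,s_+],\quad\ee_2=[W,s_+],$$
$$\cK=\{|y|\le W+\tfrac12,\ \ s_-+\delta'\le s\le1-\delta/2\}.$$
Let $J_0,J_1,J_2$ be the horizontal intervals of radius $\eps_2$ around $\oo,\ee_1,\ee_2$. Let $J$ be the interval of radius $\eps_1$ around $[0,s_-+\delta']$. By Lemma \ref{lem:coal} and its image under the half-turn, we may ask that
\begin{enumerate}
\item[(a)] for $\qq\in J_0$ and $\qq'\in J_i$, the differences $L(\qq,\pp)-L(\oo,\pp)$ and $L(\pp,\qq')-L(\pp,\ee_i)$ do not depend on $\pp\in\cK$;
\item[(b)] for $\qq,\qq'\in J$, the difference $L(\qq,\pp)-L(\qq',\pp)$ does not depend on $\pp\in J_1\cup J_2$.
\end{enumerate}

\emph{Step 2: planting.} Plant three strings in $\eta'$: a trunk of weight $k$ starting at $[0,s_--\rho]$, a left arm of weight $k_-$ starting at $\ee_1$, and a right arm of weight $k_+$ starting at $[W,1-\rho]$. Let $\cP$ be the event on which we have conditioned. We ask that the exceptional events of Lemma \ref{lem:string} do not occur. The configuration in $\Sigma$ is unchanged.

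Consider a path to $\bb_i$ that starts below $\sQ$. Its \emph{value} is its weight plus $h$ at its starting point. A path that meets both arms pays $c/\rho$ between them, which outweighs all three strings. A path that meets at most one string has value at most $h(\bb_i)+k+CK$, where $h$ is computed before planting. Among paths that meet the trunk and one given arm, the best value is within $20e$ of
$$h(\oo)+k-\frac{\gamma W^2}{8\delta}+k_\pm+g_i^\pm .$$
The upper bound follows from \eqref{eq:plant} and Lemma \ref{lem:string}. For the lower bound, follow the trunk, go through $\oo$ and $[\pm W,s_+]$ to the arm, follow it, and continue through $[\pm W,1]$.

Call a path to $\bb_i$ \emph{admissible} if its new unscaled loss is at most $w$. By the choice of $k$ and \eqref{eq:tune}, admissible paths to $\bb_1$ use the trunk and the left arm, and admissible paths to $\bb_2$ use the trunk and the right arm. Since $\rho$ is small, they cross $J_0$ and $J_i$. In $\Sigma$ they stay within $1/4$ of a straight segment, and since $\delta'$ is small they cross $J$.

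\emph{Step 3: the value of $A_w$.} A line contributes to $A_w$ only if two admissible paths, to $\bb_1$ and $\bb_2$, coincide up to that line and leave it from points with $\Delta(\yy_1)<\Delta(\yy_2)$. No line after time $1-\delta/2$ does so, because at that time the paths are near $-W/2$ and $W/2$.

No line up to time $s_-+\delta'$ does so either. Indeed, geodesics from $\yy_i$ to $\bb_i$ cross $J$ at points $\qq_i$ and then cross $J_i$. By (b) their ends can be exchanged at no total cost, so
$$\Delta(\yy_1)\ge\Delta(\qq_1)\ge\Delta(\qq_2)\ge\Delta(\yy_2).$$
Applied to paths of zero loss, this also shows that $Y_1$ and $Y_2$ have a common zero at time $s_-+\delta'$. So $\cc$ lies where we claimed.

On the remaining lines, $Y_i>w$ outside $\cK$. By (a), for $\pp\in\cK$ the best value of a path through $J_0$, $\pp$ and $J_i$ is a constant plus $L(\oo,\pp)+L(\pp,\ee_i)$. Hence, in unscaled units,
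$$Y_i(\pp)\wedge w=\big(L(\oo,\ee_i)-L(\oo,\pp)-L(\pp,\ee_i)\big)\wedge w\qquad(\pp\in\cK).$$
The geodesics on the right stay in $\sQ\cap\Sigma$. Since $A_w$ depends only on the functions $Y_i\wedge w$, it equals a fixed function $A^*$ of the configuration in $\sQ\cap\Sigma$.\epf

\section{Central limit theorem for the Busemann function}\label{sec:clt}

\begin{prop}\label{prop:mix}
There is $\sigma\in(0,\infty)$ with the following property. Let $x_2-x_1\to\infty$ along a sequence. Let $\Phi$ be uniformly bounded functions of $\eta$ such that, for each fixed $e$, a change of $\eta$ in a bounded region that alters no passage time by more than $e$ alters $\Phi$ by $o(1)$, uniformly. Then
$$\E\big[(A(x_1,x_2)-\sigma^2/2)\,\Phi\big]\to0 .$$
\end{prop}
\pf By \eqref{eq:AC}, \eqref{eq:exp} and Proposition \ref{prop:count}, it is enough to prove the statement, with some constant, for $X=(A_w/m)\wedge1$, where $w$ and $m$ are fixed. Positivity of $\sigma$ then follows from Theorem \ref{thm:diff}.

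Fix $\eps$ and apply Proposition \ref{prop:forget}. Take large scales $r_1>\dots>r_{J+1}$, with consecutive ratios equal to a power of $8$ larger than $1/c$. The tilings can be nested, with one uniform shift on which we condition. Let $\sQ_j$ be the cell of $\cc$ on scale $r_j$. The $\sigma$-algebras $\cG_j=\sigma(\sQ_j,\eta\setminus\sQ_j)$ increase, so $a_j=\E[X\mid\cG_j]$ is a martingale. Let $\alpha_j$ be the mean of $(A^*/m)\wedge1$ on scale $r_j$.

Regard $a_j$ as a function of a cell and the configuration outside it. For a cell $\sQ$ of the $j$th tiling, let $\cO_\sQ$ be the event that $(\sQ,\eta\setminus\sQ)$ is good and $a_j(\sQ,\eta\setminus\sQ)>\alpha_j+3\eps$. The events
$$\cP'_\sQ=\cO_\sQ\cap\cP\cap\{\sQ_{j+1}\subset\sQ\cap\Sigma\}$$
are disjoint and belong to $\cG_{j+1}$. Since $A^*$ is independent of $\cO_\sQ\cap\cP$,
$$\E[a_j-a_{j+1};\cP'_\sQ]=\E[a_j-X;\cP'_\sQ]\ge(3\eps-2\eps)\,\P(\cO_\sQ\cap\cP)\ge c\,\eps\,\P(\cO_\sQ).$$
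Sum over $\sQ$, and argue in the same way for $a_j<\alpha_j-3\eps$. We obtain
$$\E|a_j-\alpha_j|\le4\eps+\frac2{c\eps}\,\E|a_{j+1}-a_j| .$$
As $\sum_j\E(a_{j+1}-a_j)^2\le1$, the average of the left side over $j\le J$ is at most $5\eps$ if $J$ is large.

The scales are now fixed. By Lemma \ref{lem:cell}(2), emptying $\sQ_j$ changes the passage times by a tight amount. So $\Phi$ is $\cG_j$-measurable up to an error that tends to zero in probability. With $\alpha=J^{-1}\sum_{j\le J}\alpha_j$ and $|\Phi|\le1$, we conclude that $\limsup|\E[(X-\alpha)\Phi]|\le5\eps$. The number $\alpha$ does not depend on the sequence or on $\Phi$. Taking $\Phi=1$ shows that $\E X$ converges, and the statement follows.\epf

\begin{thm}\label{thm:clt}
Assume \eqref{eq:exp}. As $n\to\infty$, the process
$$x\mapsto n^{-1/2}\Big(B(\0,(nx,0))-\frac\gamma2\,nx\Big)$$
converges in law, uniformly on compact sets, to a two-sided Brownian motion of variance $\sigma^2=2\lim_{y\to\infty}\E A(0,y)$.
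\end{thm}
\pf Tightness follows from Theorem \ref{thm:diff} and the monotonicity of $h(\cdot,0)$. Let $Z=n^{-1/2}\sum_j\lambda_j\bar h(nx_j,0)$, with $\sum_j\lambda_j=0$. Then $Z=n^{-1/2}\int u(y/n)\,d\bar h(y,0)$, where $u(y)=\frac12\sum_j\lambda_j\sgn(x_j-y)$. Apply Proposition \ref{prop:cov} to $\phi=e^{itZ}$. The averaging in $\langle\partial_j\phi\rangle$ changes $e^{itZ}$ by $O(w/\sqrt n)$. Therefore
$$\E[Ze^{itZ}]=it\int u(y)\sum_j\lambda_j\sgn(x_j-y)\,\E\big[A(nx_j,ny)\,e^{itZ}\big]\,dy+o(1).$$
By Proposition \ref{prop:mix} and dominated convergence, this equals $it\sigma^2\|u\|_2^2\,\E e^{itZ}+o(1)$. So every limit of the characteristic function of $Z$ solves $\varphi'(t)=-t\sigma^2\|u\|_2^2\,\varphi(t)$.\epf

\section{Convergence to the directed landscape}\label{sec:DL}

\begin{thm}\label{thm:main}
Assume \eqref{eq:exp}, and put $\chi=(2\sigma^4/\gamma)^{1/3}$ and $\tau=(32\sigma^2/\gamma^2)^{1/3}$. As $r\to\infty$, the field $\chi^{-1}L_r(\tau x,s;\tau y,t)$ converges in law to the directed landscape, uniformly on compact subsets of $\{s<t\}$.
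\end{thm}

From now on $\cL$ denotes a subsequential limit in this normalization, for any weight distribution, and $h$ denotes a function on $\R$. Put $T_th(y)=\sup_x\{h(x)+\cL(x,0;y,t)\}$. The constants are chosen so that the parabola in \eqref{eq:shear} is $(y-x)^2/(t-s)$ and the Brownian motion has variance $2$. All Brownian motions below have this variance. We use two further properties.

\begin{enumerate}
\item[(A)] If $h$ is an independent Brownian motion with drift $2\theta$, then so is $T_th-T_th(0)$, and $\E[T_th(x)-h(x)]=\theta^2t$.
\item[(B)] The restrictions of $\cL(\cdot,0;\cdot,1)$ to $(-\infty,-N]^2$ and $[N,\infty)^2$ are independent up to an error $O(N^{-\infty})$ in total variation.
\end{enumerate}

For $\theta=0$, (A) follows from Theorem \ref{thm:clt} and Section \ref{sec:cube}, and a shear gives the other drifts. For (B), note that before the limit the geodesics with both endpoints at $-N$, or both at $N$, avoid the diagonal with probability $1-O(N^{-\infty})$. By planarity, the two restrictions can then be computed from the two half-planes. The rescaled fields $\eps^{-1/3}\cL(\eps^{2/3}x,\eps s;\eps^{2/3}y,\eps t)$ are again subsequential limits, with the same constants.

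\subsection{One time step}
In this subsection $h$ is a Brownian motion, $\tilde h=T_1h$, and $\approx$ means equality up to $O(N^{-\infty})$. By (B) and the monotonicity of maximizers, for each $a$ the two families
\begin{equation}\label{eq:split}
\begin{gathered}
\{h(x)-h(a):x\le a\}\cup\{\tilde h(x)-h(a):x\le a-N/4\},\\
\{h(x)-h(a):x\ge a\}\cup\{\tilde h(x)-h(a):x\ge a+N/4\}
\end{gathered}
\end{equation}
are independent up to $O(N^{-\infty})$ in total variation.

\begin{lem}\label{lem:excursion}
Let $b\ge N$. Put $V=\tilde h(N)-h(0)$ and $U=h(b+N)-\tilde h(b)$, and let $Z$ be the process of increments of $\tilde h$ on $[N,b]$. For any two limits $\cL$, the laws of $(V,Z,U)$ are at total variation distance $O(N^{-\infty})$, uniformly in $b$.
\end{lem}
\pf By \eqref{eq:split} at $N/2$ and $b+N/2$, we may assume that $V$ and $U$ each contain an independent Gaussian summand of variance $N$. Also $|V|,|U|\le N$ with probability $\approx1$. By Fourier inversion, it suffices to determine
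$$\E\big[e^{i\lambda V}\,\Xi(Z)\,e^{i\lambda'U}\big]$$
up to $O(N^{-\infty})$, uniformly over $|\Xi|\le1$ and $|\lambda|,|\lambda'|\le\lambda_0=(k\log N/N)^{1/2}$, for each fixed $k$.

Let $\hat V,\hat U$ be the characteristic functions of $V,U$. Put $U'=h(0)-\tilde h(-N)$ and $V'=\tilde h(b+2N)-h(b+N)$. These have the laws of $U$ and $V$. By (A), $U'+V$, $Z$ and $U+V'$ are independent Brownian increments. Using \eqref{eq:split} at $0$ and $b+N$, we get $\hat U(\lambda)\hat V(\lambda)\approx e^{-2N\lambda^2}$ and
$$\hat U(\lambda)\,\E\big[e^{i\lambda V}\Xi\,e^{i\lambda'U}\big]\,\hat V(\lambda')\approx e^{-2N\lambda^2}\,\E\Xi\;e^{-2N\lambda'^2}.$$
In particular $|\hat U|,|\hat V|\ge N^{-2k}/2$ on our range, and we may divide. So $V$, $Z$, $U$ are independent up to $O(N^{-\infty})$ in total variation. It remains to find $\hat V$.

Take $b=N$ and $S=V+U=h(2N)-h(0)$. The density $e^{\theta S-2N\theta^2}$ gives $h$ the drift $2\theta$ on $[0,2N]$. For real $|\theta|\le1$, the maximizer that defines $\tilde h(N)$ then lies in $[0,2N]$ with probability $\approx1$. So (A) gives
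\begin{equation}\label{eq:tilt}
\E\big[Ve^{\theta S-2N\theta^2}\big]\approx2N\theta+\theta^2 .
\end{equation}
The difference of the two sides is an entire function of $\theta$, bounded by $N^{Ck}$ on the disc of radius $2\lambda_0$. By the two-constants theorem, \eqref{eq:tilt} extends to the disc of radius $\lambda_0$. For $\theta=i\lambda$ the independence of $V$ and $U$ turns it into $\hat V'/\hat V\approx-2N\lambda-i\lambda^2$. Hence $\hat V(\lambda)\approx\exp(-N\lambda^2-i\lambda^3/3)$ for every limit.\epf

The factor $e^{-i\lambda^3/3}$ is the symbol of the Airy semigroup that appears in the formulas of Matetski, Quastel \& Remenik \cite{MQR}.

\begin{lem}\label{lem:corridor}
Fix $m$ and let $R\le N^m$. Let $\varphi,\psi$ be functions on $[-R,R]$ with $\psi-\varphi\ge N^2$, each varying by at most $N$ on intervals of length $2N$. Fix the value of $h(-R-N)$. For any two limits $\cL$, the probabilities of $\{h\ge\varphi,\ \tilde h\le\psi\mbox{ on }[-R,R]\}$ differ by $O(N^{-\infty})$.
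\end{lem}
\pf Extend $\varphi,\psi$ by constants, and let $\mathsf m=(\varphi+\psi)/2$. We explore from $a=-R-N$, in steps of length $N$, until we pass $R$. If $h(a)<\mathsf m(a)$, reveal $h$ on $[a,a+N]$ and move to $a+N$. Otherwise reveal $\tilde h$ from $a+N$ up to the first grid point $b\ge a+N$ with $\tilde h(b)<\mathsf m(b)$ or $b\ge R$. Then reveal $h(b+N)$ and move to $b+N$.

When we are at $a$, all earlier observations are determined by the first family in \eqref{eq:split}. The next move is determined by $h(a)$ and the second family. By Lemma \ref{lem:excursion}, summed over $b$, its law does not depend on $\cL$, up to $O(N^{-\infty})$. There are polynomially many grid points. So the same is true for the law of the whole exploration.

With probability $\approx1$ we have $|\tilde h-h|\le N$, and both functions vary by at most $N$ on intervals of length $2N$, throughout the range. Then $\tilde h\le\mathsf m+CN<\psi$ wherever $\tilde h$ is not revealed in $[-R,R]$, and $h\ge\mathsf m-CN>\varphi$ wherever $h$ is not revealed. So the exploration decides the event.\epf

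\subsection{Comparison with the classical model}
We use three known results.

First, the classical model converges to the directed landscape (Dauvergne \& Vir\'ag \cite{DV}). So the landscape is one of our limits. Its operators $T^1_t$ define the KPZ fixed point.

Second, the classical Busemann function is the height function of the stationary Hammersley process \cite{CP}, whose space-time picture is invariant in law under the half-turn (Cator \& Groeneboom \cite[Section 3]{CG1}). Let $\mu$ be the law of Brownian motion with $h(0)$ distributed according to Lebesgue measure. In the limit, $(h,T^1_th)$ and $(-T^1_th(-\,\cdot),-h(-\,\cdot))$ have the same law under $\mu\otimes\P$. Together with the half-turn invariance of $\cL$, this gives, for $G\ge0$,
\begin{equation}\label{eq:dual}
\E\int1\{h\ge\varphi\}\,G(T^1_th)\,d\mu=\E\int1\{h\ge T^1_t\varphi\}\,G(h)\,d\mu .
\end{equation}

Third, we use the characterization of Dauvergne \& Zhang \cite[Theorem 1.3]{DZ}. Consider random operators $\cK_{s,t}$ acting on finitely supported functions (equal to $-\infty$ elsewhere), with rational data. Suppose that $\cK_{s,t}\varphi$ has the law of $T^1_{t-s}\varphi$, that the operators are independent on disjoint time intervals and commute with adding constants, and that $\varphi'\le\cK_{s,u}\varphi$ implies $\cK_{u,t}\varphi'\le\cK_{s,t}\varphi$. Then they are given by the variational formula of a directed landscape.

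As in \cite{DZ}, we exchange one short time step at a time. As in \cite{QS}, we work under a common invariant measure.

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}: }
Let $T^2$ belong to a subsequential limit for $F$. Its operators satisfy all the conditions of \cite{DZ}, except possibly the first. So it suffices to show that $T^2_t\varphi$ and $T^1_t\varphi$ have the same law for finitely supported $\varphi$. Below, composed operators are independent.

Let $\varphi_0$ and $-\psi_0$ be finitely supported, and fix $s,t>0$. For $\eps=t/n$ and $u\in[0,1]$, put
$$Z_k(u)=\E\,\mu\big(h\ge\varphi_0,\ \ T^2_{s+t-k\eps}T^1_{s+k\eps}h\le\psi_0+u\big).$$
We claim that $\int_0^1|Z_{k+1}-Z_k|\,du=o(\eps)$, uniformly in $k<n$.

The inequality $T_vh\le\psi_0$ is equivalent to $h(x)\le\inf_y\{\psi_0(y)-\cL(x,0;y,v)\}$ for all $x$. By this and \eqref{eq:dual}, $Z_{k+1}$ and $Z_k$ are the values for $j=1$ and $j=2$ of
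$$\E\,\mu\big(h\ge\varphi,\ T^j_\eps h\le\psi+u\big).$$
Here $\varphi$ and $-\psi$ are independent. They are the evolutions, forward and backward, of $\varphi_0$ and $-\psi_0$ over times in $[s,s+t]$.

The constraints at $x=0$ confine $h(0)$ to an interval whose length has all moments. So we may discard events of probability $O(\eps^\infty)$. Let $\delta$ be small, and put $N=\eps^{-\delta}$, $\theta=N^2$ and $\varrho=N^2\eps^{1/3}$. By the parabolic decay of $\varphi$ and $-\psi$, we may ignore the constraints outside $[-N,N]$. We may assume that $|T^j_\eps h-h|\le\varrho$ on $[-2N,2N]$.

Evolve Brownian motions with drifts $\pm2\theta$ in the landscape that produces $\varphi$. With probability $1-O(\eps^\infty)$, their maximizers for targets in $[-2N,2N]$ lie on opposite sides of the support of $\varphi_0$. By path crossing and (A), the increments of $\varphi$ on $[-2N,2N]$ then lie between those of two Brownian motions with drifts $\pm2\theta$. The same holds, independently, for $\psi$.

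If $\psi+u-\varphi\ge\varrho$ on $[-N,N]$, we can therefore rescale the time step to one and apply Lemma \ref{lem:corridor}. This case contributes $O(\eps^\infty)$ to $|Z_{k+1}-Z_k|$.

In the remaining case we bound each of the two terms. There is a point $x\in\eps^{2/3}\Z\cap[-N,N]$ at which $\varphi$, $h$ and $\psi+u$ are within $C\varrho$ of each other. For given $\varphi,\psi$, this confines $(u,h(x))$ to a set of measure $C\varrho^2$. Moreover the increments of $h$ from $x$ lie between those of $\varphi$ and $\psi$, up to $C\varrho$. Given $\varphi$ and $\psi$, let $p_+$ and $p_-$ be the probabilities that this holds on $[x,x+\theta^{-2}]$ and on $[x-\theta^{-2},x]$. The two sides of $h$ are independent, and
$$\E\,p_+p_-\le\big(\E p_+^2\;\E p_-^2\big)^{1/2}.$$
By the Brownian comparison, $\E p_\pm^2$ is bounded by the probability that four independent Brownian motions, with drifts at most $2\theta$ and started within $C\varrho$ of the origin, stay for time $\theta^{-2}$ in the cone
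$$\{z_1<z_2<z_4,\ \ z_1<z_3<z_4\}.$$
Without drift, this probability is $O((\varrho\theta)^{\zeta_0})$, where $\zeta_0$ is the degree of the positive homogeneous harmonic function of the cone (DeBlassie \cite{De}). For the larger cone $\{z_1<z_2<z_4\}$ that function is the Vandermonde determinant, of degree $3$. By strict domain monotonicity of the first Dirichlet eigenvalue, $\zeta_0>3$. The Girsanov density has bounded moments, so with drift the bound holds for any $\zeta\in(3,\zeta_0)$. In total this case contributes at most
$$CN\eps^{-2/3}\varrho^2(\varrho\theta)^\zeta\le C\eps^{\zeta/3-C\delta},$$
which is $o(\eps)$ for small $\delta$. This proves the claim.

Since $Z_0$ and $Z_n$ do not depend on $n$, they agree for almost every $u$, and by right-continuity at $u=0$. The sets $\{h\ge\varphi_0,\ \tilde h\le\psi_0\}$ form a generating $\pi$-system of finite measure. Hence $T^2_{s+t}T^1_sh$ and $T^2_sT^1_{s+t}h$ have the same law for $\mu$-almost every $h$.

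Let $\varphi$ be supported on finitely many points $x_i$. Consider the functions $h$ with $h(x_i)\ge\varphi(x_i)-1/n$, with $h\le\varphi(x_i)+1/n$ within $1/n$ of $x_i$, and with $h(x)\le|x|-n$ elsewhere. They have positive $\mu$-measure, and their evolutions converge to those of $\varphi$ as $n\to\infty$. So the equality in law holds for $\varphi$. Finally let $s\to0$ and use continuity.\epf

Theorem \ref{thm:main} and \cite{BDJ} give \eqref{eq:TW}. We also obtain the transition for the Busemann function, which was proved in \cite{CP} for the classical model. Other directions $\alpha$ reduce to $5\pi/4$ by \eqref{eq:sym}.

\begin{coro}\label{coro:bus}
Assume \eqref{eq:exp}, and let $n\to\infty$. If $x\ne t$, then $n^{-1/2}\bar B(\0,(nx,nt))$ converges in law to a centered Gaussian variable of variance $\sigma^2|x-t|$. On the diagonal, $\bar B(\0,(n,n))/(\chi n^{1/3})$ converges in law to the Baik--Rains distribution.
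\end{coro}
\pf Write the first variable as a horizontal increment of length $n|x-t|$, plus a diagonal increment. The latter is of order $n^{1/3}$, so Theorem \ref{thm:clt} applies. By Theorems \ref{thm:clt} and \ref{thm:main}, the second variable converges to $T^1_1h(0)$, where $h$ is a Brownian motion with $h(0)=0$. This limit does not depend on $F$, and Baik \& Rains \cite{BR} identified it in the classical model.\epf

Our proof gives no formula for $\gamma$ or $\sigma$, and no rate of convergence. It does not cover lattice last-passage percolation, where the symmetry \eqref{eq:sym} is missing. There the shape function is now known to be differentiable \cite{JRS}, but we would need a curvature estimate like \eqref{eq:curv}.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:reg}}
Take $\zz=\0$. Suppose a geodesic between two points of $\lambda Q_r$ reaches a slanted side of $2\lambda Q_r$, and cut it there. One part changes the offset in the same direction as the whole path, by more and in less time. So its $|\bar f|$ is at least that of the whole. The other part has $|\bar f|\ge c\lambda r^{1/3}$, by \eqref{eq:curv}. This exceeds $3(2\lambda)^\beta r^{1/3}$ for large $\lambda$, a contradiction. This proves (1).

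Let $\pp\in\lambda Q_r$. For dyadic $\mu\ge2\lambda$, let $\uu_\mu$ be the point of the ray from $\pp$ at time $-\mu r$. Let $v_\mu r^{-1/3}$ be the change of offset per unit time on the chord $\uu_\mu\pp$. Then $v_\mu\to0$. If $|v_{2\mu}|\le1/2$, then $\uu_\mu\in4\mu Q_r$ by (1), and $f$ is additive at $\uu_\mu$ up to $3(4\mu)^\beta r^{1/3}$. The curvature of $f$ gives $|v_\mu-v_{2\mu}|\le C\mu^{(\beta-1)/2}$. By downward induction, $|v_\mu|\le C\mu^{(\beta-1)/2}$.

Take $\mu$ of order $\lambda^{2/(1+\beta)}$, so that $\uu_\mu$ has offset $O(\lambda r^{2/3})$. For $\qq\in\lambda Q_r$,
$$\bar B(\pp,\qq)\ge\bar L(\uu_\mu,\qq)-\bar L(\uu_\mu,\pp)\ge-C\mu^\beta r^{1/3}.$$
Exchanging $\pp$ and $\qq$ proves (2), for any $\beta'>2\beta/(1+\beta)$.

A path as in (3) contains a part, with endpoints in $2\lambda Q_r$, on which $|\bar f|\ge c\lambda r^{1/3}$. So (3) follows from (2).\epf

\subsection{Proof of Lemma \ref{lem:cheap}}
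We combine a first-moment bound in the style of Alexander \cite{Al} with a change of intensity in the style of Newman \& Piza \cite{NP}. Put $\rho=M^{1/2}$, $\theta=\rho^{-0.01}$ and $X_\rho=\bar L(\0,(\rho,\rho))$. We claim that
\begin{equation}\label{eq:gain}
\P(X_{\rho'}\ge u)\ge e^{-2\theta u}\quad\mbox{for some }\rho'\asymp\rho\mbox{ and }u\in[\rho^{0.05},C\rho].
\end{equation}
Cutting paths at the times $k\rho$ and rounding positions to integers gives
$$\E e^{\theta X_{m\rho}}\le\Big(C\sum_{j\ge1}\E e^{\theta\bar L(\0,(j,\rho))}\Big)^m .$$
The left side is at least $e^{-o(m)}$, by Jensen's inequality. So the sum is at least $1/C$. By \eqref{eq:first} and Jensen's inequality, the terms with $j\notin[\rho/C,C\rho]$ are negligible. By \eqref{eq:sym} and $\bar f\le0$, some $\rho_1\asymp\rho$ has $\E e^{\theta X_{\rho_1}}\ge c/\rho$. Hence
$$\P(X_{\rho_1}\ge u)\ge c\rho^{-2}e^{-\theta u}\quad\mbox{for some integer }u\in[-\rho^{0.02},C\rho].$$
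If $u\ge\rho^{0.05}$, this is \eqref{eq:gain}.

Otherwise $\P(X_{\rho_1}\ge-\rho^{0.02})\ge\exp(-2\rho^{0.04})$. By \eqref{eq:conc} and \eqref{eq:curv}, at least half of this probability comes from paths in $\{|d|\le\rho^{0.8}\}$. Shrink the plane by the factor $\rho'/\rho_1$, where $\rho'=\rho_1-\rho^{0.1}$. The intensity becomes $1+O(\rho^{-0.9})$. On a region of area $C\rho^{1.8}$, the density with respect to intensity one has bounded second moment. By the Cauchy--Schwarz inequality, $\P(X_{\rho'}\ge\gamma\rho^{0.1}/2)\ge c\exp(-4\rho^{0.04})$. This gives \eqref{eq:gain} again.

Let $k=\lceil(K+D)s/u\rceil$, so that $k\rho'\le CM^{0.985}$. Let $\cH$ be the event that each of $k$ consecutive diagonal squares of side $\rho'$ has centered passage time at least $u$. Then $\P(\cH)\ge e^{-2\theta ku}\ge\exp(-CM^{0.505})$. Lemma \ref{lem:heavy} applies by \eqref{eq:conc}. By \eqref{eq:first}, a weight above $CM$ has probability at most $e^{-M}$.\epf

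\subsection{Proof of Proposition \ref{prop:tight}}
\emph{The Busemann function.} Fix a large $p$ and $R<\infty$. Let $K=1\vee\sup_{1\le r\le R}\|h_r(0,1)\|_p$, which is finite. Take $r\le R$ and $1\le u\le r^{1/5}$. Put $S=\{|y|\le u,\ 0\le s\le1\}$, $\vv=[0,1]$ and $\theta=cur^{-1/3}$, with $c$ small.

The function $h^\theta$ has the law of $h$ composed with \eqref{eq:sym}. Horizontal increments of $h$ are controlled by Theorem \ref{thm:diff}, diagonal increments by $K$, and increments within unit squares by monotonicity. By chaining, the suprema over $S$ of $|h-\E h|$ and $|h^{\pm\theta}-\E h^{\pm\theta}|$ have $L^p$ norm at most $CK\sqrt u\,r^{1/3}$.

If the ray from $\vv$ meets a slanted side of $S$ at $\qq$, then
$$\bar h(\vv)-\bar h(\qq)=\bar L(\qq,\vv)\le\bar h^{\pm\theta}(\vv)-\bar h^{\pm\theta}(\qq).$$
For one of the signs, the right side differs by at most twice the supremum above from a number below $-cu^2r^{1/3}$. Hence
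\begin{equation}\label{eq:exit}
\P(\mbox{the ray from $\vv$ meets a slanted side of }S)\le(CKu^{-3/2})^p .
\end{equation}

Let $X=\bar h(\vv)$, and let $U$ be the largest centered weight of a path in $S$ from the bottom of $S$ to $\vv$. Outside the event in \eqref{eq:exit}, $|X-U|$ is at most the supremum of $|\bar h|$ on the bottom of $S$. Let $X',U'$ be the translates of $X,U$ by $[3u,0]$. Then $U$ and $U'$ are independent, and $X-X'$ is a difference of two horizontal increments. All horizontal terms are at most $ur^{1/3}$, with probability $1-O(u^{-\infty})$. It follows that, for an independent copy $X''$ of $X$,
$$\P\big(|X-X''|>6ur^{1/3}\big)\le(CKu^{-3/2})^p .$$
This also holds for $u>r^{1/5}$, because $\|X\|_q\le C_q\sqrt r$ for every $q$, by Theorem \ref{thm:diff} and the reflection symmetry. Since $\E X=0$, integration gives $\|X\|_p\le CK^{2/3}r^{1/3}$. So $K\le CK^{2/3}$, and $K$ is bounded uniformly in $R$. Chaining gives the equicontinuity of $h_r$.

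\emph{Passage times.} Take $\theta=ur^{-1/3}$ with $u\le r^{1/5}$, and points $\uu,\vv$ whose rescaled coordinates lie in a compact subset of $\{s<s'\}$. By \eqref{eq:exit} and \eqref{eq:sym}, the hypothesis of \eqref{eq:cross} holds with probability $1-O(u^{-\infty})$. Apply the image of \eqref{eq:cross} under the half-turn to $\0$ and the point where the ray from $\vv=[0,1]$ meets the axis. This gives
$$\bar h(\vv)\ge\bar L(\0,\vv)\ge\bar h(\vv)-Cu^2r^{1/3}$$
with probability $1-O(u^{-\infty})$. Larger deviations are covered by \eqref{eq:conc}. This proves the moment bound for $L_r$.

Now move an endpoint horizontally or diagonally by a rescaled distance $\delta$ that corresponds to at least one unscaled unit. Use \eqref{eq:cross} with $u=\delta^{-1/10}$, in both directions for a horizontal move, and together with super-additivity for a diagonal move. The change of $L_r$ has $L^p$ norm at most $C_p\delta^{1/3}$. Chaining and monotonicity give equicontinuity, and bounded moments of the supremum, on compact subsets of $\{s<s'\}$.

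Finally consider all pairs in $\lambda Q_r$. For dyadic $\rho\ge r^{3/4}$, take those with time difference in $[\rho,2\rho]$ and aspect ratio in $[1/2,2]$. They are covered by $(2\lambda r/\rho)^C$ images, under translations and \eqref{eq:sym}, of a fixed compact set of pairs on scale $\rho$. Using high moments, the supremum of $|L-f|$ over them has $L^p$ norm at most $C_p(\lambda r/\rho)^{0.01}\rho^{1/3}$. The other pairs span rectangles with sides at most $C\lambda r^{3/4}$. For them, a union bound over a grid of mesh $1/(\lambda r)$ gives $C_p(\lambda r)^{0.01}(\lambda r^{3/4})^{1/3}$. Summing over $\rho\le\lambda r$ bounds $\dev(\lambda Q_r)$. Summing over $\rho\le\delta r$ gives the statement about close times.\epf

\begin{thebibliography}{99}
\bibitem{AK} I. Alevy and A. Krishnan. Negative correlation of adjacent Busemann increments. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022).
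\bibitem{Al} K. S. Alexander. A note on some rates of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{AB} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
\bibitem{BDJ} J. Baik, P. Deift and K. Johansson. On the distribution of the length of the longest increasing subsequence of random permutations. \emph{J. Amer. Math. Soc.} 12 (1999).
\bibitem{BR} J. Baik and E. Rains. Limiting distributions for a polynuclear growth model with external sources. \emph{J. Stat. Phys.} 100 (2000).
\bibitem{BS} J. Baik and T. Suidan. A GUE central limit theorem and universality of directed first and last passage site percolation. \emph{Int. Math. Res. Not.} (2005).
\bibitem{BHS} R. Basu, C. Hoffman and A. Sly. Nonexistence of bigeodesics in integrable models of last passage percolation. arXiv:1811.04908.
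\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.
\bibitem{BaSh} E. Bates and X. Shen. Negative association of Busemann functions in exponential last-passage percolation. arXiv:2608.07236.
\bibitem{vdB} J. van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. \emph{J. Appl. Probab.} 33 (1996).
\bibitem{BK} J. van den Berg and H. Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{BM} T. Bodineau and J. Martin. A universality property for last-passage percolation paths close to the axis. \emph{Electron. Comm. Probab.} 10 (2005).
\bibitem{CG1} E. Cator and P. Groeneboom. Hammersley's process with sources and sinks. \emph{Ann. Probab.} 33 (2005).
\bibitem{CG2} E. Cator and P. Groeneboom. Second class particles and cube root asymptotics for Hammersley's process. \emph{Ann. Probab.} 34 (2006).
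\bibitem{CPshape} E. Cator and L. P. R. Pimentel. A shape theorem and semi-infinite geodesics for the Hammersley model with random weights. arXiv:1001.4706.
\bibitem{CP} E. Cator and L. P. R. Pimentel. Busemann functions and equilibrium measures in last passage percolation models. arXiv:0901.2450.
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem{DV} D. Dauvergne and B. Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.
\bibitem{DZ} D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
\bibitem{De} R. D. DeBlassie. Exit times from cones in $\R^n$ of Brownian motion. \emph{Probab. Theory Related Fields} 74 (1987).
\bibitem{GPS} C. Garban, G. Pete and O. Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26 (2013).
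\bibitem{GQ} Y. Gu and J. Quastel. Integration by parts and invariant measure for KPZ. arXiv:2409.08465.
\bibitem{Ha} J. M. Hammersley. A few seedlings of research. \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, vol.~1 (1972).
\bibitem{HN} C. D. Howard and C. M. Newman. Geodesics and spanning trees for Euclidean first-passage percolation. \emph{Ann. Probab.} 29 (2001).
\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.
\bibitem{Ke} H. Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73 (1986).
\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press (2018).
\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{Ne} C. M. Newman. A surface view of first-passage percolation. \emph{Proc. ICM Z\"urich 1994}, Birkh\"auser (1995).
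\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).
\bibitem{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).
\end{thebibliography}

\end{document}
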